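\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\C{{\mathbb C}}
\renewcommand\P{{\mathbb P}}
\newcommand\R{{\mathbb R}}
\newcommand\Q{{\mathbb Q}}
\newcommand\B{{\mathbb B}}
\newcommand\Qbar{\overline{\mathbb Q}}
\newcommand\cX{\mathcal X}
\newcommand\cR{\mathcal R}
\newcommand\eps{\varepsilon}
\newcommand\fg{\mathfrak g}
\newcommand\fk{\mathfrak k}
\newcommand\fs{\mathfrak s}
\newcommand\fn{\mathfrak n}
\newcommand\Aut{\operatorname{Aut}}
\newcommand\ad{\operatorname{ad}}

\begin{document}

\title[Geometry of finite orbits]{Geometry of finite orbits for groups of automorphisms of projective varieties}
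\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Cantat and Dujardin showed that certain large groups of surface automorphisms have Zariski dense finite orbits only when they come from an abelian surface. We prove such a characterization in all dimensions. Let $\Gamma$ be a finitely generated group of automorphisms of a complex projective variety $X$, acting strongly irreducibly on a space of divisor classes that has dimension at least two and contains an ample class. If the finite orbits are Zariski dense, then the normalization of $X$ is a finite quotient of an abelian variety, on which $\Gamma$ lifts to affine maps. We deduce a description of all finite orbits, a Manin--Mumford theorem, and uniform bounds on curves. The results apply to every finitely generated non-elementary group of automorphisms of a projective hyperk\"ahler manifold.
\end{abstract}

\maketitle

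\section{Introduction}

Let $X$ be an irreducible complex projective variety and $\Gamma$ a finitely generated subgroup of $\Aut(X)$. Call a point of $X$ {\bf special} if its $\Gamma$-orbit is finite. When $\Gamma$ acts linearly on an abelian variety, all torsion points are special. We ask whether a large group can have many special points for any other reason.

For surfaces there is the following theorem of Cantat and Dujardin. Related results on affine surfaces are in \cite{DF} and \cite{Ab}.

\begin{theorem}\cite[Theorem B]{CD}\label{surfaces}
Let $X$ be a smooth projective surface and $\Gamma$ a group of automorphisms with both parabolic and loxodromic elements, all defined over a number field. If the special points are Zariski dense, then $X$ is a desingularization of a finite quotient of an abelian surface, and $\Gamma$ comes from that abelian surface.
\end{theorem}

\noindent
The proof uses two tools that belong to dimension two: a classification of invariant measures, and the rigidity theorem of Cantat and Dupont \cite{CDu} (see also \cite{FT}). The question in arbitrary dimension is the motivating problem of \cite{DTA}, which treats fiberwise translations, and Filip \cite{Fi} proposes the case of Calabi--Yau manifolds. Jang \cite{Ja} recognizes torus quotients among hyperk\"ahler manifolds, but from a different hypothesis, namely that volume is the measure of maximal entropy. We know of no analogue of Theorem \ref{surfaces} in dimension at least three.

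Our main theorem has no restriction on the dimension, the singularities or the field of definition.

\begin{theorem}\label{main}
Let $(X,\Gamma)$ be strongly polarized. The special points are Zariski dense if and only if $(X,\Gamma)$ is Kummer and has at least one special point.
\end{theorem}

Write $N^1(X)$ for the real vector space of numerical classes of Cartier divisors. The pair $(X,\Gamma)$ is {\bf strongly polarized} if there is a $\Gamma$-invariant subspace $\Pi\subset N^1(X)$ of dimension at least $2$ which contains an ample class and is irreducible under every finite index subgroup of $\Gamma$. The pair is {\bf Kummer} if the normalization of $X$ is the quotient of an abelian variety $A$ by a finite group, and every element of $\Gamma$ lifts to an affine automorphism of $A$.

The strategy comes from the work of DeMarco and Mavraki on postcritically finite parameters \cite{DM}. They apply arithmetic equidistribution to several metrized line bundles with the same small points, slice the resulting identities between wedge products of currents, and conclude with a local rigidity theorem for the Mandelbrot set. Here the group supplies infinitely many such bundles, whose classes lie in the finite-dimensional space $\Pi$. Equidistribution and slicing force their curvature currents to satisfy the same linear relations as their classes. No existing rigidity theorem applies to this situation, and most of the paper is spent proving one (Theorem \ref{rigidity}).

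Strong polarization passes to periodic subvarieties. Theorem \ref{main} therefore determines all special points, whether or not they are dense.

\begin{theorem}\label{MM}
Let $(X,\Gamma)$ be strongly polarized. There are finitely many abelian varieties $A_j$, possibly of dimension zero, and finite morphisms $\Psi_j:A_j\to X$ such that the special points are exactly the images of the torsion points. An irreducible subvariety of $X$ has a Zariski dense set of special points if and only if it is the image of a torsion coset in some $A_j$.
\end{theorem}

Call these images {\bf special subvarieties}. As in \cite{DM}, the classification leads to a uniform bound.

\begin{theorem}\label{uniform}
Let $(X,\Gamma)$ be strongly polarized, and fix a projective embedding of $X$. For each $D$ there is a constant $M(D)$ such that every curve of degree at most $D$ with no special component contains at most $M(D)$ special points.
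\end{theorem}

On Calabi--Yau manifolds, ampleness can be weakened. A group of automorphisms of a hyperk\"ahler manifold is {\bf non-elementary} if its image in $\mathrm{GL}(N^1(X))$ is not virtually abelian.

\begin{theorem}\label{CY}
Let $X$ be a projective manifold with $K_X\equiv0$. Suppose that $\Gamma$ satisfies the definition of strong polarization with ``big and nef'' in place of ``ample''. This holds whenever $X$ is hyperk\"ahler and $\Gamma$ is non-elementary. Then there is an equivariant birational morphism $X\to X_0$ with $(X_0,\Gamma)$ strongly polarized. In particular, if the special points are Zariski dense, then $X$ is a resolution of a finite quotient of an abelian variety, on which $\Gamma$ lifts to affine maps.
\end{theorem}

\begin{remark}
Some irreducibility is needed in Theorem \ref{main}, since a single automorphism of positive entropy on a K3 surface has Zariski dense periodic points. Some positivity is needed too: let $\mathrm{SL}_2(\mathbb Z)$ act on $E^2\times Y$, where $E$ is an elliptic curve and the action on the variety $Y$ is trivial.
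\end{remark}

Our arguments do not reach the following.

\begin{question}
Does Theorem \ref{main} have an analogue for groups of birational maps? Is the number of varieties $A_j$ in Theorem \ref{MM} bounded in algebraic families?
\end{question}

\medskip\noindent{\bf Outline.} Section \ref{reduction} contains the arithmetic argument and reduces Theorem \ref{main} to Theorem \ref{rigidity}. In Section \ref{regularity} we show that the currents are real analytic on an open set. Section \ref{flatness} shows that they are flat there and constructs the abelian variety. Theorems \ref{MM}, \ref{uniform} and \ref{CY} are proved in Section \ref{applications}.

\section{Proof of Theorem \ref{main}}\label{reduction}

Let $(X,\Gamma)$ be strongly polarized, and put $d=\dim X$ and $m=\dim\Pi$. We may assume that $X$ is normal. Fix an equivariant resolution $\tilde X\to X$. Wedge products of currents are taken on $\tilde X$ in the sense of Bedford and Taylor, and $dd^c\log|z|$ is the Fubini--Study form.

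Call $f\in\Gamma$ {\bf proximal} if $f^*|_\Pi$ has a unique eigenvalue $\lambda_f$ of maximal modulus, and it is simple. Then $\lambda_f$ has a nef eigenclass $\theta_f$. A {\bf linear family of Green currents} is a linear map $\theta\mapsto T_\theta$ which assigns to each $\theta\in\Pi$ a closed real $(1,1)$-current in that class, with continuous local potentials on $X$, such that
\begin{enumerate}
\item[(a)] $\gamma^*T_\theta=T_{\gamma^*\theta}$ for all $\gamma\in\Gamma$;
\item[(b)] $T_{\theta_f}\ge0$ for all proximal $f$;
\item[(c)] there is a probability measure $\mu$ with $T_\theta^d=(\theta^d)\,\mu$ for all $\theta$.
\end{enumerate}
By (a) and (c), $\mu$ is $\Gamma$-invariant. The proof has an arithmetic half and an analytic half.

\begin{theorem}\label{equidistribution}
If the special points are Zariski dense, then some conjugate of $(X,\Gamma)$ under $\Aut(\C)$ carries a linear family of Green currents.
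\end{theorem}

\begin{theorem}\label{rigidity}
If $(X,\Gamma)$ carries a linear family of Green currents, then it is Kummer.
\end{theorem}

\subsection{Limit classes}
An irreducible linear group that preserves a properly convex cone contains proximal elements \cite[Proposition 1.1]{Be}. This applies to the nef cone of $\Pi$. Let $G$ be the identity component of the Zariski closure of $\Gamma$ in $\mathrm{GL}(\Pi)$, and let $\Gamma^\circ$ be the finite index subgroup of $\Gamma$ that maps into $G$. The group $G$ is irreducible, is proximal, and preserves the polynomial $\theta^d$. It is therefore semisimple with no compact factor, and $\lambda_f>1$ for all proximal $f$. Every class lies between two multiples of an ample class of $\Pi$, so $\|(f^n)^*\|=O(\lambda_f^n)$ on all of $N^1(X)$.

\begin{lemma}\label{classes}
There are conjugate proximal elements $f_0,\dots,f_m$, with eigenvalue $\lambda$ and eigenclasses $\theta_0,\dots,\theta_m$, an ample positive combination $\alpha$ of the $\theta_i$, an integer $1\le k\le d/2$ and a number $0<c<1$ such that
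\begin{enumerate}
\item any $m$ of the $\theta_i$ form a basis of $\Pi$;
\item $\theta_i^{k+1}\alpha^{d-k-1}=0$, and $\theta_i^k\theta_j^k\alpha^{d-2k}>0$ for $i\ne j$;
\item $\theta_{i,n}:=\lambda^{-n}(f_i^n)^*\alpha=\theta_i+O(\lambda^{-cn})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $f\in\Gamma^\circ$ with $f$ and $f^{-1}$ both proximal \cite[Chapter 6]{BQ}, and put $\theta^\pm=\theta_{f^{\pm1}}$. By irreducibility, each of $\theta^\pm$ is a limit of multiples of $\Gamma^\circ$-translates of the other. They thus have the same numerical dimension $k$.

We claim that $(\theta^+)^a(\theta^-)^b$ has positive degree for all $a,b\le k$. The argument is that of Dinh and Sibony \cite{DS}. Use induction on $a+b$, with $a,b\ge1$, and put $\Theta=(\theta^+)^{a-1}(\theta^-)^{b-1}$. The polynomials $P^\pm(\beta)=\Theta\,\theta^\pm\beta^{d-a-b+1}$ are positive on ample classes. They are eigenvectors of $f$ with different eigenvalues, so they are not proportional. In particular $a+b\le d$.

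Suppose that $\Theta\theta^+\theta^-$ has degree zero. For ample $\beta$, the form $q(x,y)=\Theta xy\beta^{d-a-b}$ has one positive eigenvalue, by the Hodge index theorem. The class $x=P^-(\beta)\theta^+-P^+(\beta)\theta^-$ is $q$-orthogonal to $\beta$ and has $q(x,x)\ge0$, so it lies in the kernel of $q$. This says that $d\log P^+=d\log P^-$ at every ample $\beta$, a contradiction.

Now take $\theta_i=\gamma_i^*\theta^+$ and $f_i=\gamma_i^{-1}f\gamma_i$. The conditions in (1) and (2) do not depend on the choice of ample class. By the claim and irreducibility, they hold for $(\gamma_0,\dots,\gamma_m)$ in a nonempty Zariski open subset of $G^{m+1}$. The class $\alpha=\sum\theta_i$ is interior to the nef cone of $\Pi$, hence ample. Rescaling the $\theta_i$ then gives (3).
\end{proof}

\subsection{Arithmetic equidistribution}
We first recall the Green current of a proximal element $f$. Choose smooth forms $s(\beta)$ on $\tilde X$ representing the classes $\beta\in N^1(X)$, linearly in $\beta$, and write $f^*s(\beta)=s(f^*\beta)+dd^cw(\beta)$ with $w$ linear. Then
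$$\lambda_f^{-n}(f^n)^*s(\beta)=s\big(\lambda_f^{-n}(f^n)^*\beta\big)+dd^cw_n(\beta),$$
where
$$w_n(\beta)=\lambda_f^{-n}\sum_{j<n}w\big((f^{n-1-j})^*\beta\big)\circ f^j .$$
We have $|w_n(\beta)|\le C|\beta|$, and $w_n(\theta_f)$ converges uniformly. In the limit we obtain the unique current $T_f$ of class $\theta_f$ with continuous potentials and $f^*T_f=\lambda_fT_f$. If $\omega_\beta$ is a semipositive form in an ample class $\beta$, then
\begin{equation}\label{green}
\lambda_f^{-n}(f^n)^*\omega_\beta\longrightarrow T_f\qquad\text{as $n\to\infty$ and then $\beta\to\theta_f$,}
\end{equation}
with uniform convergence of potentials. In particular $T_f\ge0$.

\begin{proof}[Proof of Theorem \ref{equidistribution}]
Let $K$ be a finitely generated field over which $X$, $\tilde X$, $\Gamma$ and a basis of $N^1(X)$ are defined. Spread $X$ out to a projective family $\cX\to B$, where $B$ is an integral $\Q$-variety with function field $K$ and an \'etale map $\phi:B\to\mathbb G_m^e$. Let $\bar E$ be the pullback of $\mathcal O(1,\dots,1)$ from $(\P^1)^e$, with its canonical toric metric. The points $b$ with $\phi(b)$ torsion have height zero for $\bar E$. Call them torsion parameters.

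The special points form the union of the fixed loci of the finite index subgroups, and these loci are defined over $K$. So the special $\overline K$-points are Zariski dense. Each spreads out to a multisection, in which the points over torsion parameters are dense. We obtain a sequence $x_j\in\cX(\Qbar)$ of special points over torsion parameters which is generic, meaning that each proper closed subset contains only finitely many terms.

By a nef bundle $\bar P$ we mean a nef Hermitian $\Q$-line bundle on some projective model of $\cX$ over $\mathbb Z$, and $P$ denotes its class on the generic fiber. Each ample rational class $\beta$ comes from a nef bundle $\bar\beta$. For large $n$, the class $\sum_i(f_i^n)^*\beta-2(m+1)\beta$ is ample by Lemma \ref{classes}. As in \cite{Ka}, it follows that
$$\sum_ih_{\bar\beta}(f_i^nx)\ge2(m+1)h_{\bar\beta}(x)-C$$
over all torsion parameters in a dense open subset of $B$. Apply this to a point of largest height in a finite orbit. We find that
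\begin{equation}\label{bounded}
\limsup_jh_{\bar\beta}(\gamma x_j)\le C_\beta\qquad\text{for all }\gamma\in\Gamma .
\end{equation}

Following Moriwaki \cite{Mw}, put $[\bar P_0\cdots\bar P_d]=(\bar P_0\cdots\bar P_d\cdot\bar E^e)/E^e$, where $E^e$ is computed on $B$. Let $\bar P$ and $\bar Q$ be nef, with $P^d>dP^{d-1}Q$. Then
\begin{equation}\label{siu}
\liminf_jh_{\bar P-\bar Q}(x_j)\ge\frac{[\bar P^{d+1}]-(d+1)[\bar P^d\bar Q]}{(d+1)V}
\end{equation}
for some $V$ between $P^d-dP^{d-1}Q$ and $P^d$. To see this, apply Yuan's arithmetic Siu inequality \cite[Theorem 2.2]{Yu} and Minkowski's theorem to $\bar P+s\bar E$ and $\bar Q$, and let $s\to\infty$. The heights of the $x_j$ do not depend on $s$. Intersection numbers containing $\bar E^{e+1}$ vanish, so numerator and denominator both have order $s^e$, and their leading terms give \eqref{siu}.

Pass to a subsequence whose Galois orbits converge weakly to a measure $\nu$ on a fixed projective model. Let $\varphi$ be a function such that the trivial bundle with metric $e^{-\varphi}$ is a difference $\bar M_1-\bar M_2$ of nef bundles. Such functions are dense among the continuous functions invariant under complex conjugation. Let $\bar L$ be a nef bundle whose class stays in a compact set of ample classes, and suppose that $\eps=\limsup h_{\bar L}(x_j)\le1$.

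Inequality \eqref{siu} with $\bar P=\bar L+\bar M_1+\bar M_2$ and $\bar Q=0$ bounds all mixed intersection numbers of $\bar L,\bar M_1,\bar M_2$, independently of $\bar L$. Now take $\bar P=\bar L+t\bar M_1$ and $\bar Q=t\bar M_2$ with $t>0$ small. This gives
$$\eps+t\int\varphi\,d\nu\ \ge\ t\int_{B(\C)}\Big(\int_{X_b}\varphi\,\frac{c_1(\bar L)^d}{L^d}\Big)d\mathsf m(b)-Ct^2,$$
where $\mathsf m$ is the normalized pullback under $\phi$ of Haar measure on the compact torus. Apply this to $\pm\varphi$. The two integrals then differ by a quantity that tends to $0$ with $\eps$.

Let $g_1,\dots,g_r$ be proximal elements and $t_1,\dots,t_r$ positive rationals with $\theta=\sum t_i\theta_{g_i}$ ample. Take $\bar L=\sum t_ir_{i,n}(g_i^n)^*\bar\beta_i$, with rationals $r_{i,n}\sim\lambda_{g_i}^{-n}$. By \eqref{bounded}, $\eps\to0$ as $n\to\infty$. Next let $\beta_i\to\theta_{g_i}$, and use \eqref{green} on each fiber together with dominated convergence. We obtain
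$$\nu=\int_{B(\C)}\frac{\big(\sum t_iT_{g_i,b}\big)^d}{\theta^d}\,d\mathsf m(b).$$
The left side does not depend on the $g_i$ or the $t_i$. Slicing over $B$, the same is true of the integrand, for almost every $b$. Almost every $b$ also defines an embedding of $K$ into $\C$. Fix such a $b$ and replace $X$ by its conjugate $X_b$. There is now a probability measure $\mu$ with
$$\Big(\sum t_iT_{g_i}\Big)^d=\Big(\sum t_i\theta_{g_i}\Big)^d\mu .$$
Both sides are polynomial in the $t_i$, so the identity holds for all real $t_i$.

Any linear relation among the $\theta_g$ can be written as an equality of two ample positive combinations, by adding $\alpha$ to both sides. The corresponding positive currents have continuous potentials, the same big class on $\tilde X$, and the same Monge--Amp\`ere measure. By the uniqueness theorem for the Monge--Amp\`ere equation \cite[Theorem A]{BEGZ}, they are equal. (This use of uniqueness goes back to \cite{YZ}.) So $\theta_g\mapsto T_g$ extends to a linear map on $\Pi$, which satisfies (a), (b) and (c).

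Finally, let $\theta$ be near $\alpha$. Then $T_\theta\ge0$, and its potential relative to a K\"ahler form on $X$ is plurisubharmonic on the connected fibers of $\tilde X\to X$. It is therefore constant on them, and descends to a continuous function on $X$. These $\theta$ span $\Pi$.
\end{proof}

\subsection{Conclusion}
\begin{lemma}\label{torsion}
Let $(X,\Gamma)$ be strongly polarized and Kummer, with quotient map $\Psi:A\to X$. Suppose that $\Psi(0)$ is special. Then the special points are the images of the torsion points.
\end{lemma}

\begin{proof}
The lifts of $\Gamma$ form a group with a finite index subgroup fixing $0$, so torsion points have finite orbits. Conversely, a non-torsion point with finite orbit generates an infinite subgroup of $A$ fixed by a finite index subgroup. Its Zariski closure contains a curve $C$. Then $\theta\mapsto\Psi^*\theta\cdot C$ is a nonzero linear form on $\Pi$ invariant under a finite index subgroup, which is impossible.
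\end{proof}

Being Kummer is invariant under $\Aut(\C)$. So Theorem \ref{main} follows from Theorems \ref{equidistribution} and \ref{rigidity} and Lemma \ref{torsion}. The next two sections prove Theorem \ref{rigidity}.

\section{Small charts and regularity}\label{regularity}

Fix a linear family of Green currents and the data of Lemma \ref{classes}. Write $T_\alpha=\omega+dd^cg$, where $g$ is continuous on $X$ and $\omega$ is a positive combination of Fubini--Study forms. The positive current $T_{\theta_i}^{k+1}$ has degree zero, so
\begin{equation}\label{HMA}
T_{\theta_i}^{k+1}=0\qquad(0\le i\le m).
\end{equation}
Let $U$ be the set of smooth points of $X$ near which every $T_\theta$ is a real analytic form and $T_\alpha$ is positive definite. Each $T_{\gamma^*\alpha}$ lies between two positive multiples of $T_\alpha$, so the open set $U$ is $\Gamma$-invariant. In this section we prove:

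\begin{theorem}\label{analytic}
The set $U$ is nonempty.
\end{theorem}

\subsection{Charts that carry mass}
Let $\B$ be the unit ball of $\C^d$. We count inverse branches as in \cite{BD} and \cite{Di}. The additional point is that the branches must carry a definite part of the possibly singular measure $\mu$.

\begin{prop}\label{charts}
For $n$ in an infinite set, there are injective holomorphic maps $\psi_n:\B\to X$ such that
\begin{enumerate}
\item $f_i^n\circ\psi_n$ converges locally uniformly to a map $\pi_i$ of rank at most $k$, for each $i$;
\item $\lambda^{nd}\mu(\psi_n(\frac12\B))$ is bounded below by a positive constant.
\end{enumerate}
\end{prop}

\begin{proof}
Put $R=\lambda^n$. Constants are independent of $n$ unless we say otherwise. Choose a very ample $N$ with $N-\alpha$ ample, and let $\omega_N$ be its Fubini--Study form. There is a continuous $g_0$ with $\omega_N+dd^cg_0\ge T_\alpha$. Composing $(f_0^n,\dots,f_m^n)$ with the Segre map gives an embedding $\Phi:X\to\P^q$, with $q$ fixed. Put
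$$L=\sum_i(f_i^n)^*N,\qquad\omega_\Phi=\sum_i(f_i^n)^*\omega_N,\qquad\hat T=\omega_\Phi+dd^c\sum_ig_0\circ f_i^n .$$
By Lemma \ref{classes} and (c), $L^d\le CR^d$ and $R^d\mu\le C\hat T^d$.

\smallskip\noindent{\it Step 1: a projection.}
Choose at random a projection $p:\C^{q+1}\to\C^{d+1}$ with orthonormal rows. Almost surely, $F=p\circ\Phi$ is a finite morphism to $\P^d$. Let $\omega_F$ be the pullback of the Fubini--Study form. For a lift $\hat x$ of $\Phi(x)$, put
$$\tau(x)=\log\frac{|\hat x|}{|p\hat x|}\ge0,\qquad J(x)=\frac{\omega_F^d}{\omega_\Phi^d}(x).$$
By unitary invariance, the law of $(\tau(x),J(x))$ at a smooth point depends on neither $x$ nor $n$. We have $J>0$ almost surely. Also $\tau J$ has finite mean, since $J\le e^{2d\tau}$ and $\ker p$ has codimension $d+1$. Fix a small $\delta>0$. By Markov's inequality, we can choose $p$ and a constant $J_0(\delta)>0$ with
\begin{equation}\label{projection}
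\int\tau\,\omega_F^d\le CR^d,\qquad\omega_\Phi^d\{J<J_0\}\le\delta R^d .
\end{equation}
The ramification divisor $\cR$ of $F$ on $\tilde X$ has class $K_{\tilde X}+(d+1)L$. Hence $\cR\cdot L^{d-1}\le CR^d$.

For $x\notin\cR$, normalize $|p\hat x|=1$. Let $\sigma_x$ be the local inverse of $p$ on the cone over $\Phi(X)$ that sends $p\hat x$ to $\hat x$, and let $\sigma_{x,j}$ be the homogeneous term of degree $j$ in its Taylor series. Let $\varrho\ge0$ be the upper semicontinuous regularization of
$$x\longmapsto\sup_{j\ge0}\frac1{j+1}\log\|\sigma_{x,j}\| .$$
If $\varrho(x)\le t$, then $\sigma_x$ is holomorphic and bounded on a ball, with radius and bound depending only on $t$.

\smallskip\noindent{\it Step 2: $R^{-d}\omega_F^d\{\varrho>t\}\to0$ as $t\to\infty$, uniformly in $n$.}
Over a general line in $\P^d$, the map $F$ has at most $CR^d$ ramification points, counted with multiplicity. If $r$ of them lie over a disc, then all but at most $2r$ sheets over that disc are univalent. Average over the discs of radius $\eta$ in all lines. Outside a set of $\omega_F^d$-measure $C\eta^2R^d$, the germ $\sigma_x$ then extends to radius $\eta$ along half of the lines through $F(x)$.

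By the Sibony--Wong theorem \cite{SW}, such a germ extends to a ball of radius $\eta/C$. By Fubini's theorem and \eqref{projection}, the mean of the plurisubharmonic function $\log|\sigma_x|$ on this ball is at most $t'$, outside a further set of measure $CR^d/t'$. For the remaining $x$, the submean inequality and Cauchy's estimates bound $\varrho(x)$ almost everywhere in terms of $\eta$ and $t'$.

\smallskip\noindent{\it Step 3: passage to $\mu$.}
For a holomorphic choice of lift $\hat x$, the quantity $\|\sigma_{x,j}\|$ is $|p\hat x|^{j-1}$ times the norm of a holomorphic function. So $dd^c\varrho\ge-\omega_F$ outside $\cR$. If $h$ is a local Jacobian of $F$ on $\tilde X$, the inverse function theorem gives an inverse branch on a ball of radius at least $|h|^2/C_n$. Hence $\varrho+2\log|h|$ is locally bounded above. It follows that
$$dd^c\max(\varrho,t)=S_t-\omega_F-2[\cR]$$
on $\tilde X$, where $S_t$ is a closed positive current of class $L+2\cR$.

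The function $\chi=1+(\max(\varrho,t)-\max(\varrho,2t))/t$ takes values in $[0,1]$. It vanishes on $\{\varrho\le t\}$, equals $1$ on $\{\varrho\ge2t\}$, and satisfies $dd^c\chi=(S_t-S_{2t})/t$. The potential of $\hat T-\omega_\Phi$ is uniformly bounded, so integration by parts gives
$$\Big|\int\chi\,(\hat T^d-\omega_\Phi^d)\Big|\le\frac Ct(L+2\cR)\cdot L^{d-1}\le\frac{CR^d}t .$$
Therefore
$$\mu\{\varrho\ge2t\}\le C\Big(\delta+J_0^{-1}R^{-d}\omega_F^d\{\varrho>t\}+\frac1t\Big).$$
Choose $\delta$ and then $t$, independently of $n$, so that this is at most $1/2$.

\smallskip\noindent{\it Step 4: choice of a branch.}
Cover $\P^d$ by the halves of finitely many small coordinate balls. By Step 3, for infinitely many $n$, one fixed ball $\B$ has the following property: the inverse branches $\psi:\B\to X$ of $F$ with $\tau\circ\psi\le C$ satisfy $\sum_\psi\mu(\psi(\frac12\B))\ge1/C$.

For these branches, the maps $\Phi\circ\psi$ have holomorphic lifts bounded above and below. They thus form a normal family, and the Chern--Levine--Nirenberg inequality gives $R^d\mu(\psi(\frac12\B))\le C$. There are at most $L^d$ branches, so at least $R^d/C$ of them have $R^d\mu(\psi(\frac12\B))\ge1/C$. On the other hand, Lemma \ref{classes} gives
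$$\sum_\psi\int_{\psi(\B)}(f_i^n)^*\omega_N^{k+1}\wedge\omega_F^{d-k-1}\le CR^d\,\theta_{i,n}^{k+1}\alpha^{d-k-1}=o(R^d).$$
So among these branches there is one for which the integrals are $o(1)$ for all $i$. Take it as $\psi_n$ and pass to a convergent subsequence.
\end{proof}

\subsection{The limit is a web}
Let $H:\theta\mapsto H_\theta$ be a linear map from $\Pi$ to constant real $(1,1)$-forms on $\C^d$. An {\bf $(R,\eps)$-chart with Hessian $H$} is an injective holomorphic map $\psi:\B\to X$ such that
$$R\,\psi^*T_\theta=H_\theta+\eps\,dd^cv_\theta\qquad(\theta\in\Pi),$$
where $v:\B\to\Pi^*$ is continuous and $|v|\le1$.

\begin{prop}\label{web}
There is an $H^0$ such that, for every $\eps>0$, there are $(R,\eps)$-charts with Hessian $H^0$ and arbitrarily large $R$. Moreover $H^0_\alpha>0$, each $H^0_{\theta_i}$ is semipositive of rank $k$, and the kernels of $H^0_{\theta_i}$ and $H^0_{\theta_j}$ span $\C^d$ for $i\ne j$.
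\end{prop}

\begin{proof}
By (a) and Proposition \ref{charts},
$$\lambda^n\psi_n^*T_{\theta_{i,n}}=(f_i^n\psi_n)^*T_\alpha\longrightarrow\pi_i^*T_\alpha ,$$
with locally uniform convergence of potentials. By linearity, $\lambda^n\psi_n^*T_\theta$ converges in the same sense to a current $S_\theta$ for every $\theta$, and $S_{\theta_i}=\pi_i^*T_\alpha$. By continuity of the Monge--Amp\`ere operator,
\begin{equation}\label{limitMA}
S_\theta^d=(\theta^d)\,\mu_\infty
\end{equation}
for a nonzero measure $\mu_\infty$, which gives no mass to proper analytic subsets.

In particular $S_{\theta_i}^k\wedge S_{\theta_j}^k\ne0$ for $i\ne j$, so $(\pi_i,\pi_j)$ has generic rank $2k$. Choose a point in the support of $\mu_\infty$ at which all these maps have rank $2k$. Near it, the fibers of the $\pi_i$ form foliations whose conormal bundles $W_i$ meet pairwise in $0$. The current $S_{\theta_i}$ has a potential that is constant along the $i$-th foliation, so its wave front set lies in $W_i$. But $S_{\theta_i}$ is also a linear combination of the other $S_{\theta_j}$. Its wave front set is therefore empty, and every $S_\theta$ is smooth near this point. (This is Abel's argument for the regularity of abelian relations in a web.)

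Choose a nearby point $z_0$ where $\mu_\infty$ has positive density, and put $H^0_\theta=S_\theta(z_0)$. The stated properties of $H^0$ follow from \eqref{limitMA} and Lemma \ref{classes}. For the charts, take $z\mapsto\psi_n(z_0+rz)$ and $R=\lambda^n/r^2$, with $r$ small and then $n$ large.
\end{proof}

\subsection{Improvement of flatness}
We now show that one good chart forces regularity at all smaller scales. The scheme is the usual compactness argument for elliptic equations, as in \cite{Sa}. Here the compactness is supplied by the dynamics, through the next lemma.

\begin{lemma}\label{disc}
Consider the holomorphic maps $\zeta$ from the unit disc to $X$ with $\zeta^*T_\alpha=dd^cw$ and $|w|\le M$. On compact subsets, these maps $\zeta$ are uniformly Lipschitz and the functions $w$ are equicontinuous.
\end{lemma}

\begin{proof}
We have $\zeta^*\omega=dd^c(w-g\circ\zeta)$, with a uniformly bounded potential. If the derivatives were unbounded, Zalcman's lemma would give a nonconstant entire curve on which $\omega$ has a bounded potential. This contradicts Liouville's theorem for subharmonic functions. So $g\circ\zeta$ is equicontinuous, and so is $w-g\circ\zeta$, which is bounded and has bounded Laplacian.
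\end{proof}

\begin{prop}\label{improve}
There are $r\in(0,\frac14)$, $\eps_0>0$ and $C_0$ with the following property. Suppose that $\psi$ is an $(R,\eps)$-chart with Hessian $H$, where $R^{-c}\le\eps\le\eps_0$ and $|H-H^0|\le\eps_0$. Then there is a real polynomial map $q$ of degree at most $2$, with coefficients bounded by $C_0$, such that $|v-q|\le r^{2+c}$ on $r\B$.
\end{prop}

\begin{proof}
Consider a sequence of such charts with $\eps\to0$ and $H\to H^0$. We show that a subsequence of the functions $v$ converges uniformly on $\frac13\B$ to a function with a universal $C^3$ bound on $\frac14\B$. The proposition then follows by contradiction, using the Taylor polynomial of the limit and any sufficiently small $r$.

Equation \eqref{HMA} gives
\begin{equation}\label{expand}
H_{\theta_i}^{k+1}+\eps\,dd^c\Big(v_{\theta_i}\sum_{j=0}^k(R\psi^*T_{\theta_i})^j\wedge H_{\theta_i}^{k-j}\Big)=0 .
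\end{equation}
By the Chern--Levine--Nirenberg inequality, $H_{\theta_i}^{k+1}=O(\eps)$. So $H_{\theta_i}$ has $d-k$ eigenvalues of size $O(\eps)$. The span $K_i$ of the corresponding eigenvectors converges to $\ker H^0_{\theta_i}$.

Choose $n$ with $\lambda^n\le R/\eps<\lambda^{n+1}$. Since $\eps\ge R^{-c}$, we have $\theta_{i,n}=\theta_i+O(\eps)$. For $z\in\frac34\B$ and a vector $e\in K_i$ of length $\frac14$, put $\zeta(t)=f_i^n\psi(z+te)$. By (a),
$$\zeta^*T_\alpha=\frac{\lambda^n\eps}R\,dd^c\Big(v_{\theta_{i,n}}(z+te)+b|t|^2\Big),\qquad b=O(1).$$
The factor $\lambda^n\eps/R$ lies in $[\lambda^{-1},1]$. By Lemma \ref{disc}, the functions $v_{\theta_{i,n}}$ are equicontinuous in the directions of $K_i$. The same is then true of $v_{\theta_i}$, which differs from $v_{\theta_{i,n}}$ by $O(\eps)$.

Let $\Delta_h$ denote the difference operator with step $h$. Any $h$ can be written, for each $i\ge1$, as $h_i+h_i'$ with $h_i\in K_i$, $h_i'\in K_0$ and $|h_i|+|h_i'|\le C|h|$. Since $v_{\theta_0}$ is a linear combination of $v_{\theta_1},\dots,v_{\theta_m}$, the difference $\Delta_{h_1}\cdots\Delta_{h_m}v_{\theta_0}$ tends to $0$ uniformly with $h$. By equicontinuity along $K_0$, so does $\Delta_h^mv_{\theta_0}$. As $v$ is bounded, Marchaud's inequality for moduli of smoothness shows that the functions $v_{\theta_0}$ are equicontinuous on $\frac12\B$. The same argument applies to each $v_{\theta_i}$.

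Let $v^\infty$ be a uniform limit. Dividing \eqref{expand} by $\eps$ and passing to the limit, we find that
\begin{equation}\label{linear}
dd^cv^\infty_{\theta_i}\wedge(H^0_{\theta_i})^k\qquad(0\le i\le m)
\end{equation}
are constant forms of universally bounded size. The operator in \eqref{linear} has injective symbol. Indeed, for a $(1,0)$-covector $\xi\ne0$, the form $\xi\wedge\bar\xi\wedge(H^0_{\theta_i})^k$ vanishes only if $\xi$ annihilates $\ker H^0_{\theta_i}$. This happens for at most one $i$, and the remaining $\theta_i$ span $\Pi$. Interior estimates for overdetermined elliptic systems now give the $C^3$ bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{analytic}]
In the setting of Proposition \ref{improve}, the map $z\mapsto\psi(rz)$ is an $(R/r^2,r^c\eps)$-chart with Hessian $H+\eps\,dd^cq$. We still have $(R/r^2)^{-c}\le r^c\eps$. So the proposition can be iterated, and the Hessian changes by $O(\eps)$ in total.

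Start from a chart given by Proposition \ref{web}, with $\eps$ small and $R$ large, and iterate at every center in $\frac12\B$. By Campanato's criterion, the potentials $u_\theta$ of $R\psi^*T_\theta$ are of class $C^{2,c}$ there, with $dd^cu_\theta$ close to $H^0_\theta$. They satisfy the system $(dd^cu_{\theta_i})^{k+1}=0$, whose linearization is close to a multiple of \eqref{linear} and so has injective symbol. Difference quotients and Schauder estimates show that $u$ is smooth. Applying the adjoint of \eqref{linear} to the system produces a determined elliptic system of order four with analytic coefficients. By Morrey's theorem \cite{Mo}, $u$ is real analytic.
\end{proof}

\section{Flatness and uniformization}\label{flatness}

On $U$, the finite invariant measure $\mu$ is a smooth positive volume form. A {\bf flat chart} is a local biholomorphism from an open subset of $\C^d$ to $U$ that pulls every $T_\theta$ back to a constant form. Call a tangent vector $e$ of $U$ {\bf unstable} if, for some $f\in\Gamma$, its length for the metric $T_{(f^{-n})^*\alpha}$ tends to $0$.

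\subsection{Local symmetries}
The construction of local symmetries below follows the method of Gromov and Zimmer \cite{Gr}.

\begin{prop}\label{flat}
Every $x\in U$ lies in a flat chart, and the tangent space at $x$ is spanned by unstable vectors.
\end{prop}

\begin{proof}
{\it Step 1: $G$ acts near $x$.}
Consider the scalar invariants $I$ of the family $(T_\theta)$. These are the complete contractions formed from the curvature of $T_\alpha$, the forms $T_{\theta_i}$, and their covariant derivatives. Invariants separate the orbits of the unitary group, so two analytic germs with the same invariants are isomorphic.

For $a\in G$, the form $T_{a\alpha}$ has the same determinant as $T_\alpha$, by (c). It is thus positive definite, since $G$ is connected. Let $I_x(a)$ be the value of $I$ at $x$ for the family $(T_{a\theta})_\theta$. Because the determinant does not depend on $a$, this is a polynomial in $a$ of degree bounded in terms of $I$. We have $I_{\gamma x}(a)=I_x(\gamma^*a)$ for $\gamma\in\Gamma^\circ$.

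The map $x\mapsto I_x$ therefore sends $\mu|_U$ to a finite $\Gamma^\circ$-invariant measure on a finite-dimensional representation of $G$. A linear group preserving a finite measure is relatively compact on the span of its support. As $G$ has no compact quotient, it acts trivially on that span. So $I_x$ is a constant function of $a$, for every $x\in U$.

Hence, for each $a\in G$, there is a biholomorphic germ $\phi$ fixing $x$ with $\phi^*T_\theta=T_{a\theta}$ for all $\theta$. Such a germ is determined by its derivative. These germs form a Lie group, an extension of $G$ by a compact group. Its Lie algebra contains a copy $\fg$ of the Lie algebra of $G$, which acts on $V=T_xX$.

Let $D\in\fg$ correspond to the logarithm of the hyperbolic part of a proximal element $f\in\Gamma^\circ$, and put $\chi=\frac12\log\lambda_f$. Let $V'\ne0$ be a real submodule of $V$. The map sending $\theta$ to the quadratic form of $T_\theta(x)$ on $V'$ is nonzero and equivariant, hence injective. So $\|e^{tD}|_{V'}\|^2$ is comparable to $\lambda_f^t$ for $t>0$, and
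\begin{equation}\label{weight}
\text{the largest eigenvalue of $D$ on every nonzero submodule of $V$ is $\chi$.}
\end{equation}
The form $T_{\theta_f}(x)$ is a multiple of $\lim e^{-2\chi t}(e^{tD})^*T_\alpha(x)$. It is definite on the eigenspace $V_\chi$, and the other eigenspaces lie in its kernel. The vectors of $V_\chi$ are unstable. By \eqref{weight} and complete reducibility, they generate the module $V$. By Zariski density, their images under the germs attached to elements of $\Gamma^\circ$ span $V$, and these images are unstable.

\smallskip\noindent{\it Step 2: homogeneity.}
Each scalar invariant, as a function on $U$, is preserved by the germs $\phi$. Its differential at $x$ is thus a $\fg$-invariant covector, and vanishes by \eqref{weight}. This holds at every point, so all the invariants are locally constant. Let $\fk$ be the Lie algebra of germs of vector fields at $x$ that preserve the complex structure and every $T_\theta$. By Singer's theorem \cite{Si}, in the form valid for rigid analytic structures \cite{Gr}, the evaluation map $\fk\to V$ is surjective.

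The algebra $\fg$ acts on $\fk$ by derivations, and evaluation is equivariant. Its kernel is the Lie algebra of a compact group normalized by $\fg$, so $\fg$ acts trivially on it. In particular $\chi$ is the largest eigenvalue of $D$ on $\fk$, and $\fk_\chi\cong V_\chi$.

\smallskip\noindent{\it Step 3: the nilradical is transitive.}
Choose a $\fg$-invariant Levi decomposition $\fk=\fs\ltimes\mathfrak r$. Then $\fg$ acts on $\fs$ by inner derivations. So $D=D'+\ad Y$ on $\fk$, where $Y\in\fs$ has $DY=0$, the operator $D'$ commutes with $\ad\fs$, and both summands are diagonalizable over $\R$.

Each eigenspace of $D'$ is an $\fs$-module, so $\ad Y$ has trace zero on it. A negative eigenvalue of $\ad Y$ on $\fk_\chi$ would thus give an eigenvalue of $D$ larger than $\chi$. Hence the eigenvalues of $\ad Y$ on $\fk_\chi$ are nonnegative. On the other hand, $T_{\theta_f}$ is closed and $\fk$-invariant, so it defines a $2$-cocycle on $\fk$. This cocycle is nondegenerate on $\fk_\chi$ and has $Y$ in its kernel. So $\ad Y$ acts symplectically on $\fk_\chi$, and has trace zero. Therefore $\ad Y=0$ on $\fk_\chi$.

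If $\fg$ acted nontrivially on $\fs$, then $\fs$ would have nonzero image in $V$. By \eqref{weight}, $D|_\fs=\ad Y|_\fs$ would have the eigenvalue $\chi$, a contradiction. So $\fg\cdot\fk=\fg\cdot\mathfrak r$, which lies in the nilradical $\fn$ of $\fk$. Since $V=\fg\cdot V$, the map $\fn\to V$ is surjective. An element of its kernel acts on $V$ by a nilpotent skew-symmetric map, so it is a Killing field with zero $1$-jet and vanishes.

A neighborhood of $x$ is thus isomorphic to an open subset of a nilpotent Lie group, on which the complex structure and all the $T_\theta$ are left invariant. A nilpotent group with a left invariant K\"ahler structure is abelian \cite{Ha}. Its exponential coordinates give a flat chart.
\end{proof}

\subsection{Proof of Theorem \ref{rigidity}}
The last step is modeled on the characterization of Latt\`es maps in \cite{BL}. Let $\Psi$ be a flat chart on a polydisc, with $\Psi^*T_\theta=H_\theta$. By Proposition \ref{flat}, we may assume that the coordinate directions are unstable. We extend $\Psi$ to $\C^d$ one variable at a time.

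Suppose that $\Psi$ is holomorphic on a product $\Omega\times\Omega'$, with $\Omega\subset\C$ a disc and $\Omega'$ a product of discs and copies of $\C$. Suppose also that it is a flat chart with $\Psi^*T_\theta=H_\theta$ near almost every point. Let $f$ be an element for which the first coordinate direction is unstable. By Poincar\'e recurrence, for almost every $z$ the points $f^{-n}\Psi(z)$ return infinitely often to a compact subset of $U$. At these times they are the centers of flat charts of a fixed radius $r_0$. Applying $f^n$, we extend the germ of $\Psi$ at $z$ to a flat chart on the ellipsoid of radius $r_0$ about $z$ for the metric $H_{(f^{-n})^*\alpha}$. These ellipsoids eventually contain any compact subset of the first coordinate line through $z$.

So $\Psi$ extends along almost every line $\C\times\{z'\}$, and is flat near that line. By Lemma \ref{disc}, these extensions are uniformly Lipschitz. By Montel's theorem and the identity principle, $\Psi$ then extends continuously to $\C\times\Omega'$, holomorphically on each line. By Hartogs' lemma the extension is holomorphic. After $d$ steps we have a holomorphic map $\Psi:\C^d\to X$. The open set $O$ on which it is a flat chart with $\Psi^*T_\theta=H_\theta$ has full measure.

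Let $\Delta$ be the group of affine isometries $\delta$ of $(\C^d,H_\alpha)$ with $\Psi\circ\delta=\Psi$. It is discrete and preserves $O$. If two points of $O$ have the same image, the local transition map between them is an isometry. It is therefore affine, and belongs to $\Delta$. So $O/\Delta$ injects into $X$, and $\Delta$ has finite covolume. By Bieberbach's theorems, the translations in $\Delta$ form a lattice $\Lambda$ of finite index.

Put $A=\C^d/\Lambda$. On $A$ we have $\Psi^*T_\alpha\ge H_\alpha$, so $\Psi^*\alpha$ is ample. Thus $A$ is an abelian variety and $\Psi:A\to X$ is finite. The induced map $\C^d/\Delta\to X$ is finite and generically injective. Since $X$ is normal, it is an isomorphism.

Finally, let $\gamma\in\Gamma$. A local lift of $\gamma$ between points of $O$ is an isometry from $H_{\gamma^*\alpha}$ to $H_\alpha$. It is therefore an affine map $\hat\gamma$, and $\Psi\circ\hat\gamma=\gamma\circ\Psi$ everywhere. So $\hat\gamma$ normalizes $\Delta$, hence also $\Lambda$, and descends to $A$. This proves Theorem \ref{rigidity}, and with it Theorem \ref{main}. \qed

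\section{Special subvarieties and uniform bounds}\label{applications}

\begin{proof}[Proof of Theorem \ref{MM}]
Let $Y_j$ be the irreducible components of the Zariski closure of the special points. A finite index subgroup $\Gamma'$ preserves each of them, and the special points are dense in each. If $\dim Y_j>0$, the restriction map $\Pi\to N^1(Y_j)$ is nonzero, hence injective by irreducibility. So $(Y_j,\Gamma')$ is strongly polarized. Theorem \ref{main} and Lemma \ref{torsion} give a finite surjection $\Psi_j:A_j\to Y_j$ that maps the torsion points onto the special points of $Y_j$.

Images of torsion cosets clearly have dense special points. Conversely, let $Y$ be an irreducible subvariety with dense special points. For some $j$, a component of the closure of the torsion points in $\Psi_j^{-1}(Y)$ maps onto $Y$. By Raynaud's theorem \cite{Ra}, that component is a torsion coset.
\end{proof}

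\begin{proof}[Proof of Theorem \ref{uniform}]
The curves $C$ of degree at most $D$ lie in finitely many algebraic families, and so do their preimages $\Psi_j^{-1}(C)$. If $C$ has no special component, these preimages contain no torsion coset of positive dimension. By Raynaud's theorem and Scanlon's automatic uniformity \cite{Sc}, the number of torsion points on them is bounded in terms of the family.
\end{proof}

\begin{proof}[Proof of Theorem \ref{CY}]
The nef classes of $\Pi$ span it, by irreducibility. A class $\alpha$ interior to the nef cone of $\Pi$ is big. Since $K_X\equiv0$, the base point free theorem \cite[Theorem 3.9.1]{BCHM} shows that $\alpha$ is the pullback of an ample class under a birational morphism $X\to X_0$, with $X_0$ normal and projective. A curve is contracted if and only if it is orthogonal to all of $\Pi$. So $X_0$ does not depend on $\alpha$. It follows that $\Gamma$ acts on $X_0$, and that $\Pi$ descends to a subspace of $N^1(X_0)$ containing an ample class. Now apply Theorem \ref{main}.

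Suppose that $X$ is hyperk\"ahler and $\Gamma$ is non-elementary. The Beauville--Bogomolov form $q$ makes $\Gamma$ act on a hyperbolic space through a non-elementary discrete group. The limit set consists of nef rays. Its span $\Pi$ has dimension at least $3$ and is irreducible under every finite index subgroup. The sum $\alpha$ of classes on two distinct limit rays has $q(\alpha)>0$, so it is big by Fujiki's relation.
\end{proof}

\end{document}
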